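\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\tilde f}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The $p$-elastic flow of surfaces]{The $p$-elastic flow of closed surfaces does not blow up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the negative $L^2$-gradient flow of
$\frac1p\int(\delta^2+|A|^2)^{p/2}d\mu+\lambda\operatorname{Area}$
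for closed immersed surfaces in $\R^n$, where $p>2$ and $\delta,\lambda\ge0$ are not both zero.
For every initial immersion of class $W^{2,p}$ the flow exists for all times, and its curvature
is bounded and H\"older continuous from any positive time on. For $\delta>0$ the solution is
unique and smooth, and it converges to a critical point. In the degenerate case $\delta=0$ it is
smooth away from its flat points, and unique if the initial velocity is square integrable.
For surfaces this answers a question of Mantegazza. The main tool is a monotonicity formula
for the dissipation. We also construct global weak solutions in every dimension $m<p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed connected manifold of dimension $m\ge2$ and let $p>m$. This article is
about the negative gradient flow of the $p$-elastic energy
\[
 \E(f)=\E_\delta(f)=\frac1p\int_\Sigma(\delta^2+|A|^2)^{\frac p2}\,d\mu+\lambda\,\mu(\Sigma),
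 \qquad \delta,\lambda\ge0,\quad\delta+\lambda>0,
\]
of an immersion $f\in W^{2,p}(\Sigma,\R^n)$. Here $A$ is the second fundamental form and $\mu$
the induced measure. We write $\E'(f)\phi$ for the first variation. If there is a normal field
$\nabla\E(f)\in L^2$ with $\E'(f)\phi=\int\langle\nabla\E(f),\phi\rangle d\mu$ for all
$\phi\in W^{2,p}(\Sigma,\R^n)$, we put
\[
 y(f)=\|\nabla\E(f)\|_{L^2(\mu)},
\]
and otherwise $y(f)=\infty$. A \emph{weak solution} is a family of immersions $f_t$ which, on
compact time intervals, belongs to $L^\infty W^{2,p}\cap H^1L^2\subset C^0C^1$ and which satisfies
\begin{equation}\label{flow}
 \partial_t^\perp f=-\nabla\E(f_t)\qquad\text{for almost every }t.
\end{equation}
For $\delta=0$ this fourth order system degenerates at the \emph{flat points}, where $A=0$.

For closed curves, Blatt, Hopper and Vorderobermeier \cite{BHV} constructed global weak solutions
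and showed that they subconverge to critical points. Our main result concerns surfaces. It needs
no assumption on the size of the energy, the topology or the codimension.

\begin{theorem}\label{main}
Let $m=2$ and $p>2$. Every immersion $f_0\in W^{2,p}(\Sigma,\R^n)$ is the initial value of a weak
solution on $[0,\infty)$. Every such solution has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $t>0$,
\[
 \E(f_t)+\int_0^ty(f_s)^2\,ds=\E(f_0),\qquad y(f_t)^2\le C\Big(1+\frac1t\Big).
\]
For each $t_0>0$ the surfaces $f_t$, $t\ge t_0$, are bounded in $C^{2,\alpha}$ up to translation
and reparametrization, and
\[
 \sup_{t\ge t_0}\|A_{f_t}\|_{L^\infty}\le C(t_0).
\]
The constants and $\alpha>0$ depend only on $\Sigma,n,p,\delta,\lambda$ and a bound for $\E(f_0)$.
\item After reparametrization, locally in time, $f$ is smooth on the open set where $t>0$ and
$\delta+|A|>0$.
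\item If $\delta>0$ or $y(f_0)<\infty$, the solution is unique up to reparametrization.
\item Every sequence $t_k\to\infty$ has a subsequence along which $f_{t_k}$ converges in $C^2$,
up to translation and reparametrization, to a critical point of $\E$. If $\delta>0$, or if one of
these limits has no flat point, then after reparametrization $f_t$ converges smoothly to a
critical point as $t\to\infty$.
\end{enumerate}
\end{theorem}

In particular, the flow of $\int(1+|A|^2)^{p/2}d\mu$ deforms every closed immersed surface
smoothly into a critical one. The existence statement holds in all dimensions.

\begin{theorem}\label{weak}
Let $p>m\ge2$. Every immersion $f_0\in W^{2,p}(\Sigma,\R^n)$ is the initial value of a weak
solution on $[0,\infty)$ with $\E(f_t)+\frac12\int_0^ty(f_s)^2ds\le\E(f_0)$. Along a sequence
$t_k\to\infty$ it converges in $W^{2,p}$, up to translation and reparametrization, to a critical
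point of $\E$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The range of $p$ is sharp. For $\delta=0$ the radius of a round sphere obeys
$\dot r=-\frac{m-p}p\,m^{p/2}r^{-p-1}-\lambda m/r$. So the sphere vanishes in finite time if $p\le m$.
\item Flat points do affect smoothness. Let $\delta=0$, and let a smooth $f_0$ contain a piece of
the cylinder over a planar curve whose curvature equals its arc-length parameter $s$. By
\eqref{grad}, the leading term of $\nabla\E(f_0)$ there is $\partial_s^2(|s|^{p-2}s)$. Unless $p$
is an even integer, no solution is smooth up to $t=0$.
\item We have $y(f_0)<\infty$ for smooth $f_0$ if $p\ge3$ or if $f_0$ has no flat point. By (i)
and (iii), no solution can branch at a positive time. For $\delta=0$ we leave open uniqueness for
general initial data, and full convergence when all limits have flat points. For $m\ge3$ we make
no claim about regularity.
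\end{enumerate}
\end{remark}

The proof of Theorem \ref{main} does not differentiate the degenerate equation in time. In
Section \ref{sec:graphs} we measure how far $\E$ is from being convex in graph coordinates, which
already gives Theorem \ref{weak}. In Section \ref{sec:apriori} we show that for surfaces this
defect is of higher order than the first variation. It follows that
\[
 \tau\longmapsto \frac{e^{C\tau^\beta}}{\tau}\int_{t-\tau}^t\big(1+y(f_s)^2\big)\,ds
\]
is nondecreasing. This bounds the velocity in $L^2$ at each time, and an elliptic estimate then
bounds the curvature, uniformly as $\delta\downarrow0$. In Section \ref{sec:solutions} we use the
smooth flows themselves as a regularization to transfer these estimates to all weak solutions.
Sections \ref{sec:unique} and \ref{sec:asymp} treat uniqueness and convergence.

Several ingredients are borrowed. The parameter $\delta$ is used as in \cite{BHV}, and the
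combination of approximate normal graphs with minimizing movements comes from \cite{BHVmm}. The
monotonicity formula is a substitute for the decay of the speed along convex gradient flows
\cite{Brezis}. Bounding the time derivative first and then arguing on time slices is the strategy
of Ne\v cas and \v Sver\'ak \cite{NS} for second order systems. The elliptic estimate uses
Widman's hole-filling \cite{Widman}; related arguments appear in \cite{KLM} and, for the planar
$p$-Stokes system, in \cite{DKS}.

The search for geometric flows without singularities goes back to De Giorgi \cite{DG}. For curves
the elastic flow is of this kind \cite{DziukKS}; for $p\neq2$ see also \cite{OW,Pozzetta}.
Mantegazza \cite{Mantegazza} proved that the flow of $\int1+|\nabla^k\nu|^2d\mu$ for hypersurfaces
with unit normal $\nu$ stays smooth if $k>\lfloor m/2\rfloor$, and its convergence was shown in
\cite{MP}. For surfaces these equations have order at least six. In
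\cite[Section 9]{Mantegazza} he posed the smoothness of the flows of non-quadratic energies such
as $\int1+|A|^pd\mu$, $p>m$, as an open problem. Theorem \ref{main} shows that for surfaces this
flow never blows up and is smooth wherever it is parabolic.

For $p=m=2$ and $\delta=\lambda=0$ one obtains the Willmore flow. It converges for small energy
\cite{KS}, but in general it can become singular in finite or infinite time \cite{Blatt}. Kuwert,
Lamm and Li \cite{KLM} studied $\int(1+|A|^2)^{p/2}d\mu$ as a Sacks--Uhlenbeck type approximation
of the Willmore energy. They proved smoothness of critical points and a Palais--Smale condition.
We know of no earlier global existence result for its $L^2$-gradient flow with large data.

\section{The equation in graph coordinates}\label{sec:graphs}

We fix $\Lambda\ge1$ with $\delta,\lambda\le\Lambda$ and $\delta+\lambda\ge1/\Lambda$, and consider
immersions with $\E\le\Lambda$. Their volume and $\|A\|_{L^p}$ are bounded in terms of $p$ and
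$\Lambda$. We write $P_f$ for the normal projection of $f$, and
\[
 W=W_f=(\delta^2+|A|^2)^{1/2},\qquad Z=1+W .
\]

\subsection{Charts}
Let $h:\Sigma\to\R^n$ be a smooth immersion, $N\subset\Sigma\times\R^n$ a smooth subbundle of rank
$n-m$, and $\Pi$ the orthogonal projection onto $N^\perp$. The covariant derivative $D$ of
$\R^n$-valued tensors, the measure $dx$ and the norms $\|\cdot\|_q=\|\cdot\|_{L^q}$ refer to the
metric of $h$. We set $|w|_1=|w|+|Dw|$ and $\|w\|_{C^1}=\sup|w|_1$. If $|\Id-P_h-\Pi|\le\rho$, we
call the convex set
\[
 \U=\{h+u:\ u\in W^{2,p}(N),\ \|u\|_{C^1}<\rho\}
\]
a \emph{chart}, and the subset where $\|u\|_{C^1}<\rho/2$ its \emph{core}. The number
$\rho=\rho(m,n)$ is so small that for $f\in\overline\U$ the metrics of $f$ and $h$ differ by at
most one percent and $|\Id-P_f-\Pi|\le\frac1{10}$ in the operator norm. Unless stated otherwise,
constants depend only on $\Sigma,n,p,\Lambda$ and the chart.

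Let $f\in\overline\U$ and let $w$ be a section of $N$. Differentiating $\Pi w=0$ gives
$|\Pi Dw|\le C|w|$ and $|\Pi D^2w|\le C|w|_1$. Hence
\begin{equation}\label{gauge}
\begin{gathered}
 |w|\le C|P_fw|,\qquad |(\Id-P_f)Dw|\le\tfrac1{10}|Dw|+C|w|,\\
 |D^2w|\le C(|P_fD^2w|+|w|_1),\qquad |D^2f|\le CZ .
\end{gathered}
\end{equation}
The last inequality is the third one for $w=f-h$, since $A=P_fD^2f$. So elements of $\overline\U$
of energy at most $\Lambda$ are bounded in $W^{2,p}$. By interpolation, any two of them satisfy
\begin{equation}\label{interp}
 \|f-\tf\|_{C^1}\le C\|f-\tf\|_2^{2\beta}
\end{equation}
with some $\beta>0$. Writing $d\mu=J_f\,dx$, we put
\[
 M_f=J_fP_f,\qquad \|w\|_f^2=\int\langle M_fw,w\rangle\,dx .
\]
On $L^2(N)$ this norm is equivalent to $\|\cdot\|_2$, and
\begin{equation}\label{norms}
 \|w\|_f\le\big(1+C\|f-\tf\|_{C^1}\big)\|w\|_{\tf}.
\end{equation}
Let $\Theta_f$ be the projection onto $N$ along the tangent space of $f$. Both $M_f$ and
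$\Theta_f$ are smooth functions of $(x,Df)$. For a weak solution with values in $\U$ we have
$\partial_tf=-\Theta_f\nabla\E(f)$ and $y(t):=y(f_t)=\|\partial_tf\|_{f_t}$ for almost every $t$.

We use the compactness theorem of Langer \cite{Langer} and Breuning \cite[Theorem 1.1]{Breuning}:
for $p>m$, a sequence of $W^{2,p}$ immersions of $\Sigma$ with bounded volume and bounded
$\|A\|_{L^p}$ has a subsequence that converges in $C^1$ to an immersion, after translation and
reparametrization.

\begin{lemma}\label{charts}
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are finitely many charts, depending only on $\Sigma,n,p,\Lambda$, such that every
immersion with $\E\le\Lambda$ lies in the core of one of them after translation and
reparametrization.
\item Let $f$ be a weak solution with $\E(f_t)\le\Lambda$, $\int y^2dt\le2\Lambda$ and
$f_{t_0}\in\U$. For $C|t-t_0|^\beta<\rho-\|f_{t_0}-h\|_{C^1}$ it can be reparametrized, without
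changing $f_{t_0}$, to a weak solution in $\U$. This solution satisfies
\begin{equation}\label{holder}
 \|f_t-f_s\|_2\le C|t-s|^{1/2},\qquad\|f_t-f_s\|_{C^1}\le C|t-s|^\beta .
\end{equation}
If $f_{t_0}$ is in the core, this applies for $|t-t_0|\le\tau_0$ with a uniform $\tau_0\in(0,1]$.
\end{enumerate}
These reparametrizations preserve smoothness.
\end{lemma}

\begin{proof}
(a) Let $f_*$ be a $C^1$ immersion and $N$ a smooth bundle close to its normal bundle. The map
$(x,\nu)\mapsto f_*(x)+\nu$ is a local $C^1$ diffeomorphism near the zero section of $N$. If $h$ is
smooth and both $h$ and $f$ are $C^1$-close to $f_*$, the inverse function theorem therefore gives
\[
 f(x)=h(\varphi(x))+\nu(x),\qquad\nu(x)\in N_{\varphi(x)},
\]
with a diffeomorphism $\varphi$ that is $C^1$-close to the identity. Then $f\circ\varphi^{-1}-h$ is
a $C^1$-small section of $N$. Locally $\varphi$ is a smooth map composed with $f$. So
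$f\circ\varphi^{-1}$ is of class $W^{2,p}$, or smooth, if some reparametrization of $f$ is.

Countably many such neighbourhoods cover the separable space of $C^1$ immersions. If no finite
number of them were enough, we could choose $f_k$ with $\E(f_k)\le\Lambda$ that cannot be moved
into any of the first $k$. This contradicts the compactness theorem.

(b) For $h+u\in\overline\U$ the map $(x,\nu)\mapsto h(x)+\nu$ is a local diffeomorphism along the
section $u$. So the same construction turns immersions that are $C^1$-close to $h+u$ into graphs.
Applied to $f_t$ it gives $\varphi\in C^0C^1\cap H^1L^2$, and mollifying $f$ in time one obtains
\[
 \partial_t(f\circ\varphi^{-1})\circ\varphi=\partial_tf-df\,(d\varphi)^{-1}\partial_t\varphi .
\]
The normal velocity is unchanged, so the graphs form a weak solution. As long as this
representation exists, \eqref{gauge} and \eqref{interp} give \eqref{holder}. Hence it can be
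continued until it reaches the boundary of $\U$.
\end{proof}

\subsection{A convexity inequality}
For $f,\tf\in\U$ let
\[
 R(f,\tf)=\E(\tf)-\E(f)-\E'(f)(\tf-f).
\]
It will matter that the next estimate involves the curvature of only one of the two immersions,
and that we may choose which.

\begin{lemma}\label{convex}
There is $\eps_0\in(0,1)$ with the following property. Let $f,\tf\in\U$ and $w=\tf-f$ with
$\|w\|_{C^1}\le\eps_0$. Then both for $W=W_f$ and for $W=W_{\tf}$,
\begin{align*}
 R(f,\tf)\ge{}&c\int\big(|D^2w|^p+W^{p-2}|D^2w|^2+\lambda|Dw|^2\big)dx\\
 &-C\int\big((W^{p-2}+W^p+|w|_1^{p-2})|w|_1^2+|w|^2\big)dx .
\end{align*}
\end{lemma}

\begin{proof}
We argue at a point, in an orthonormal frame for the metric of $h$. Let $\xi_s=D(f+sw)$ and
$\zeta_s=D^2(f+sw)$. In an orthonormal frame for its own metric, $f+sw$ has the second fundamental
form $B_s=a(\xi_s)\zeta_s$, where
\[
 a(\xi)\zeta=P(\xi)\,\zeta(g^{-1/2}\,\cdot\,,g^{-1/2}\,\cdot\,),\qquad g=\xi^T\xi .
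\]
Its energy density is $\ell(s)=(\frac1pW_s^p+\lambda)J(\xi_s)$ with $W_s^2=\delta^2+|B_s|^2$.
Primes denote derivatives in $s$. By \eqref{gauge}, $|\zeta_s|\le C(1+W_s)$ and
\[
 |D^2w|\le C\big(|B_s'|+(1+W_s)|w|_1\big),\qquad
 |B_s''|\le C|Dw|\big(|D^2w|+(1+W_s)|Dw|\big).
\]
Further, $|J'|\le C|Dw|$ and $|J''|\le C|Dw|^2$. If $T$ is the tangential part of $Dw$, the second
variation of the area element and \eqref{gauge} give
\[
 J''=J\big(|P(\xi_s)Dw|_g^2+(\tr_g T)^2-\tr_g(T^2)\big)\ge c|Dw|^2-C|w|^2 .
\]
The function $B\mapsto\frac1p(\delta^2+|B|^2)^{p/2}$ is $C^2$. At $B_s$ its gradient is bounded by
$W_s^{p-1}$ and its Hessian is at least $W_s^{p-2}$. The product rule and Young's inequality now
yield
\begin{equation}\label{second}
 \ell''\ge cW_s^{p-2}|D^2w|^2+c\lambda|Dw|^2-CW_s^{p-2}(1+W_s)^2|w|_1^2-C|w|^2 .
\end{equation}

We compare $W_s$ with $W=W_f$; for $W=W_{\tf}$ replace $s$ by $1-s$ in this step. With
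$Y=W+|D^2w|$ we have
\[
 |B_s-B_0-s\,a(\xi_0)D^2w|\le C(1+Y)|Dw| .
\]
In particular $W_s\le C(Y+|w|_1)$. Any two vectors satisfy
\begin{equation}\label{segment}
 |X_0+sX_1|\ge\tfrac1{24}(|X_0|+|X_1|)
\end{equation}
for all $s\in[0,1]$ outside an interval of length $\frac14$. We apply this to $X_0=(\delta,B_0)$
and $X_1=(0,a(\xi_0)D^2w)$. For small $\eps_0$ we get $Y\le C(W_s+|w|_1)$ for these $s$, and hence
\[
 Y^{p-2}|D^2w|^2\le CW_s^{p-2}|D^2w|^2+C|w|_1^p .
\]
Now multiply \eqref{second} by $1-s$ and integrate. Taylor's formula gives the assertion up to the
additional error $C(|D^2w|^{p-2}+|D^2w|^p)|w|_1^2$. For every $\eps>0$ this is at most
$(\eps+C\eps_0^2)|D^2w|^p+C_\eps|w|_1^p$, so it can be absorbed.
\end{proof}

Adding $R(f,\tf)$ and $R(\tf,f)$ we obtain, for energies at most $\Lambda$,
\begin{equation}\label{mono}
 c\|D^2w\|_p^p\le(\E'(\tf)-\E'(f))w+C\|w\|_{C^1}^2 .
\end{equation}
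Since $\E$ is continuously differentiable on the set of $W^{2,p}$ immersions, this has the
following consequence.

\begin{corollary}\label{lsc}
Let $f_k\in\U$ with $\E(f_k)\le\Lambda$ and $\sup_k y(f_k)<\infty$ converge to $f$ in $C^1$. Then
$f_k\to f$ in $W^{2,p}$ and $y(f)\le\liminf y(f_k)$.
\end{corollary}

\subsection{Existence of weak solutions}

\begin{proof}[Proof of Theorem \ref{weak}]
We may assume that $f^0=f_0$ lies in the core of a chart from Lemma \ref{charts}(a). For a step
size $\sigma>0$ let $f^{k+1}$ minimize
\[
 \E(f)+\frac1{2\sigma}\|f-f^k\|_{f^k}^2
\]
over $\overline\U$. A minimizer exists by \eqref{gauge}, the compact embedding
$W^{2,p}\subset C^1$ and the convexity of the integrand in $D^2f$. Comparison with $f^k$ gives
\begin{equation}\label{discrete}
 \E(f^l)+\frac1{2\sigma}\sum_{k<l}\|f^{k+1}-f^k\|^2_{f^k}\le\E(f_0).
\end{equation}
So $\|f^l-f^k\|_{C^1}\le C(|l-k|\sigma)^\beta$. After decreasing $\tau_0$, we have $f^k\in\U$ for
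$k\sigma\le2\tau_0$.

For $\phi\in W^{2,p}(\Sigma,\R^n)$ and small $s$, the graph representation of $f^{k+1}+s\phi$ is a
competitor. It equals $f^{k+1}+s\Theta_{f^{k+1}}\phi+o(s)$ uniformly on $\Sigma$, and its energy is
$\E(f^{k+1}+s\phi)$. Therefore
\begin{equation}\label{EL}
 \E'(f^{k+1})\phi=-\int\Big\langle M_{f^k}\frac{f^{k+1}-f^k}\sigma,\Theta_{f^{k+1}}\phi\Big\rangle dx .
\end{equation}
Along a sequence $\sigma\to0$, the piecewise affine and the piecewise constant interpolations
converge in $C^1$, uniformly on $[0,\tau_0]$, to a family $f$. The discrete velocities converge
weakly in $L^2$ to $\partial_tf$. By \eqref{mono} and \eqref{EL}, the piecewise constant
interpolations form a Cauchy sequence in $L^pW^{2,p}$. So we can pass to the limit in \eqref{EL}.
As $P_f\Theta_f=P_f$, the result is \eqref{flow}. The energy inequality follows from
\eqref{discrete} by lower semicontinuity.

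The time $\tau_0$ does not depend on $f_0$. We repeat the construction and join the pieces by
translations and time independent $W^{2,p}$ diffeomorphisms. This gives a global solution. Finally
choose $t_k\to\infty$ with $y(t_k)\to0$, and apply Lemma \ref{charts}(a) and Corollary \ref{lsc}.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

From now on $m=2$.

\subsection{The gradient of the energy}
Let $f$ be smooth and $\delta>0$. We write $\nabla$ for the connection on normal valued tensors,
$H=\tr A$ and $S=W^{p-2}A$. Repeated indices are summed over an orthonormal frame. Under a normal
variation $V$,
\[
 \partial_td\mu=-\langle H,V\rangle d\mu,\qquad
 \tfrac12\partial_t|A|^2=\langle A_{ij},\nabla_i\nabla_jV\rangle
 +\langle A_{ij},A_{ik}\rangle\langle A_{jk},V\rangle .
\]
Integration by parts gives
\begin{equation}\label{grad}
 \nabla\E(f)=\nabla_j\nabla_iS_{ij}+\langle S_{ij},A_{ik}\rangle A_{jk}
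 -\big(\tfrac1pW^p+\lambda\big)H=\nabla_j\nabla_iS_{ij}+O(Z^{p+1}).
\end{equation}
We also note that $\langle\nabla S,\nabla A\rangle\ge W^{p-2}|\nabla A|^2$ and
$|\nabla S|\le CW^{p-2}|\nabla A|$.

\subsection{Estimates at a fixed time}
Part (c) of the next proposition is needed only for uniqueness. It involves
\[
 \D_f(w)=\int\big(W_f^{p-2}|D^2w|^2+|Dw|^2\big)dx .
\]

\begin{proposition}\label{elliptic}
Let $\delta>0$ and let $f\in\U$ be smooth with $\E(f)\le\Lambda$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $1\le q<\infty$ we have $\|Z^p\|_q\le C_q(1+y(f))^{1-1/q}$.
\item There is $\alpha\in(0,1)$ such that $y(f)\le K$ implies $\|f\|_{C^{2,\alpha}}\le C_K$.
\item Let $y(f)\le K$, and let $b$ be a field of trilinear forms with $\|b\|_{W^{1,\infty}}\le K$.
Then for all $w\in C^2(\Sigma,\R^n)$ and $\eps>0$,
\[
 \Big|\int b(\nabla\E(f),w,Dw)\,dx\Big|+\int W^{p-2}|Dw|^2dx
 \le\eps\,\D_f(w)+C_{K,\eps}\|w\|_2^2 .
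\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $F=W^{p-2}|\nabla A|^2+Z^{p+2}$.

(a) We have $\|W^{p/2}\|_2\le C$ and $\|W^{p/2}\|_{H^1}^2\le C\int F$. The Gagliardo--Nirenberg
inequality gives
\[
 \|Z^p\|_q\le C_q\Big(\int F\,d\mu\Big)^{1-1/q}.
\]
For $q=1+2/p$ this reads $\int Z^{p+2}\le C(\int F)^{2/p}$. By Simons' identity
$\Delta A=\nabla^2H+O(|A|^3)$ and \eqref{grad},
\[
 \int\langle\nabla S,\nabla A\rangle d\mu
 \le-\int\langle\nabla_j\nabla_iS_{ij},H\rangle d\mu+C\int Z^{p+2}d\mu
 \le Cy(f)+C\Big(\int F\,d\mu\Big)^{2/p}.
\]
Since $p>2$, we conclude that $\int F\,d\mu\le C(1+y(f))$. This proves (a).

(b) We work in one of finitely many coordinate discs over which $N$ is trivial. Let
$B_r\subset B_{2r}$ be concentric coordinate balls with $r\le1$, and $T_r=B_{2r}\setminus B_r$.
By (a),
\begin{equation}\label{small}
 \int_{B_{2r}}Z^{p+2}d\mu\le C_Kr^{3/2}.
\end{equation}
Apply the Gram--Schmidt process to $\partial_1f,\partial_2f$ and a frame of $N$. This gives an
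orthonormal tangent frame and an orthonormal normal frame $(\nu_a)$, both smooth functions of
$(x,Df)$. Their connection forms are bounded by $CZ$. We identify $A$ and $S$ with their
components $A^a_{ij}$ and $S^a_{ij}$, and set
\[
 G=\Gamma(A),\qquad\Gamma(X)=(\delta^2+|X|^2)^{\frac{p-2}4}X .
\]
Then
\begin{equation}\label{frames}
\begin{gathered}
 |dA-\nabla A|\le CZW,\qquad|dS-\nabla S|\le CZW^{p-1},\\
 |dG|\le C\sqrt F,\qquad |dS|+|\nabla S|\le CW^{\frac{p-2}2}\sqrt F .
\end{gathered}
\end{equation}
The map $\Gamma$ is bijective, and its derivative is symmetric and at least
$(\delta^2+|X|^2)^{(p-2)/4}$. With \eqref{segment} we find
\begin{equation}\label{Gamma}
 |\Gamma(X)-\Gamma(Q)|\ge c(\delta+|X|+|Q|)^{\frac{p-2}2}|X-Q| .
\end{equation}
Choose the constant array $Q$ such that $\Gamma(Q)$ is the mean of $G$ over $T_r$, and let
$H_Q=Q^a_{ii}\nu_a$. Then $|\nabla H_Q|\le CZ|Q|$, and $1+|Q|\le C_Kr^{-1/4}$ by \eqref{small}.

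By the Codazzi equations,
\[
 \langle\nabla_iS_{ij},\nabla_jH\rangle-\langle\nabla S,\nabla A\rangle
 =\langle\nabla_iS_{ij},\nabla_kA_{kj}\rangle-\langle\nabla_kS_{ij},\nabla_iA_{kj}\rangle .
\]
On the right the terms with $i=k$ cancel. By \eqref{frames}, the remaining ones equal
\begin{equation}\label{jac}
 *\big(dS^a_{1j}\wedge dA^a_{2j}-dS^a_{2j}\wedge dA^a_{1j}\big)+O\big(Z^{\frac{p+2}2}\sqrt F\big).
\end{equation}
Let $\eta$ be a cut-off function for $B_r$ in $B_{2r}$ with $|d\eta|\le C/r$. We multiply this
identity by $\eta$ and integrate. In the Jacobians in \eqref{jac} we write $dA=d(A-Q)$ and use
Stokes' theorem, which bounds their integral by $C\int|d\eta||dS||A-Q|$. Moreover,
\begin{align*}
 \int\eta\langle\nabla_iS_{ij},\nabla_jH\rangle d\mu
 ={}&-\int\big\langle\eta\nabla_j\nabla_iS_{ij}+\nabla_j\eta\,\nabla_iS_{ij},H-H_Q\big\rangle d\mu\\
 &+\int\eta\langle\nabla_iS_{ij},\nabla_jH_Q\rangle d\mu .
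\end{align*}
With \eqref{grad} and \eqref{frames} we arrive at
\begin{align*}
 \int_{B_r}F\,d\mu\le{}&\frac Cr\int_{T_r}\sqrt F\,W^{\frac{p-2}2}|A-Q|\,d\mu\\
 &+C(1+|Q|)\int_{B_{2r}}\big(|\nabla\E(f)|+\sqrt F\big)Z^{\frac{p+2}2}d\mu .
\end{align*}
By \eqref{Gamma}, $W^{(p-2)/2}|A-Q|\le C|G-\Gamma(Q)|$. So Poincar\'e's inequality on $T_r$ bounds
the first term by $C\int_{T_r}F$. By \eqref{small}, the second is at most $C_Kr^{1/2}$. Filling the
hole gives
\[
 \int_{B_r}F\,d\mu\le\frac C{C+1}\int_{B_{2r}}F\,d\mu+C_Kr^{1/2}.
\]
By iteration there is $\omega\in(0,1)$ with
\begin{equation}\label{morrey}
 \int_{B_r}F\,d\mu\le C_Kr^{2\omega}.
\end{equation}
Morrey's Dirichlet growth theorem bounds $G$ in $C^{0,\omega}$, and \eqref{Gamma} bounds $A$ in
$C^{0,\alpha}$ with $\alpha=2\omega/p$. Finally, $D^2f$ is determined by $P_fD^2f=A$ and by
$\Pi D^2f$, which is a smooth function of $(x,f,Df)$. This proves (b).

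(c) Here all constants may depend on $K$. By (b), for each $\kappa>0$ there is a function $\chi$
with $0\le\chi\le1$ and $|D\chi|\le C_\kappa$ that equals $1$ on $\{W\ge2\kappa\}$ and $0$ on
$\{W\le\kappa\}$. Integration by parts gives
$\int\chi^2|Dw|^2\le C_\kappa\|w\|_2\D_f(w)^{1/2}$. Hence
\[
 \int W^{p-2}|Dw|^2dx\le(2\kappa)^{p-2}\D_f(w)+C_\kappa\|w\|_2\D_f(w)^{1/2},
\]
which settles the second term in (c).

Next we claim that
\begin{equation}\label{trace}
 \int F|w|^2dx\le\eps\|Dw\|_2^2+C_\eps\|w\|_2^2 .
\end{equation}
This is a classical consequence of \eqref{morrey}, cf.\ \cite[Section 5.4]{Morrey}. Indeed, in
Euclidean coordinates the function
$\psi(z)=r^{2\omega}+\frac1{2\pi}\int_{B_r}\log\frac{2r}{|z-z'|}F(z')\,dz'$
satisfies $-\Delta\psi=F$ and $0<\psi\le Cr^{2\omega}$ on $B_r$. Testing with $|w|^2/\psi$ gives
$\int F|w|^2\le Cr^{2\omega}\int|Dw|^2$ for $w$ supported in $B_r$. A partition of unity with
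small $r$ yields \eqref{trace}.

Write $b(\nabla\E,w,Dw)dx=\langle\nabla\E,\hat b(w,Dw)\rangle d\mu$, where $\hat b$ is bilinear,
normal valued and, by (b), Lipschitz. We insert \eqref{grad} and integrate by parts. The integral
becomes
\[
 -\int\langle\nabla_iS_{ij},\hat b(\partial_jw,Dw)\rangle d\mu
 +O\Big(\int|\nabla S||w|(|Dw|+|D^2w|)+|w||Dw|\,dx\Big).
\]
A second integration by parts bounds the first of these terms by
$C\int W^{p-1}|Dw|(|Dw|+|D^2w|)$. Since $|\nabla S|\le CW^{(p-2)/2}\sqrt F$ and $F\ge1$, the total
is at most
\[
 \eps\,\D_f(w)+C_\eps\int\big(F|w|^2+W^{p-2}|Dw|^2\big)dx .
\]
The two preceding estimates finish the proof.
\end{proof}

Part (a) shows that the defect of convexity is superlinear in $\|w\|_2$, with a constant that
grows only linearly in the gradient.

\begin{corollary}\label{almost}
There is $\gamma=\gamma(p)>0$ with the following property. Let $f,\tf\in\U$ have energy at most
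$\Lambda$, and let $w=\tf-f$ satisfy $\|w\|_{C^1}\le\eps_0$. Suppose that for one of the two
immersions the estimate in Proposition \ref{elliptic}(a) holds with a number $K$ in place of
$y(f)$. Then
\[
 R(f,\tf)\ge-C(1+K)\|w\|_2^{1+\gamma}.
\]
\end{corollary}

\begin{proof}
Let $\theta=\frac12+\frac1p<1$ and $1+\gamma=\min\{\frac p{p-1},\frac1\theta\}<2$. Put
$d=\|D^2w\|_p\le C$ and $X=(1+K)^\theta\|w\|_2$. The inequalities of H\"older and
Gagliardo--Nirenberg give
\[
 \int Z^p|w|_1^2dx\le C\|Z^p\|_{\frac1{1-\theta}}\|w\|_{W^{1,2/\theta}}^2
 \le C(1+K)^\theta\|w\|_2\|w\|_{W^{2,p}}\le CX(d+\|w\|_2).
\]
By Lemma \ref{convex},
\[
 -R(f,\tf)\le CXd-cd^p+CX\|w\|_2\le C\min\{X,X^{\frac p{p-1}}\}+CX\|w\|_2 .
\]
The minimum is at most $X^{1+\gamma}\le(1+K)\|w\|_2^{1+\gamma}$. The last term obeys the same
bound up to a constant, because $\|w\|_2\le C$.
\end{proof}

\subsection{A monotonicity formula}
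We decrease $\beta$ and $\tau_0$ so that $\beta\le\gamma/2$ and so that the second bound in
\eqref{holder} is at most $\eps_0$ for $|t-s|\le\tau_0$.

\begin{theorem}\label{monotone}
Let $f$ be a weak solution in $\U$ on $[t_0,t_1]$ with $t_1-t_0\le\tau_0$ and
$\E(f_t)\le\Lambda$. Assume that each $f_t$ satisfies the estimate in Proposition
\ref{elliptic}(a). Then $\E(f_s)-\E(f_t)=\int_s^ty^2$ for all $s<t$, and
\[
 \Psi_t(\tau)=\frac{e^{C\tau^\beta}}\tau\int_{t-\tau}^t\big(1+y(s)^2\big)\,ds
\]
is nondecreasing in $\tau\in(0,t-t_0]$. For all such $t$ and $\tau$,
\begin{equation}\label{speed}
 1+y(t)^2\le\Psi_t(\tau)\le C\min\Big\{\frac1\tau,\ 1+y(t-\tau)^2\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
Let $E(t)=\E(f_t)$ and $w=f_{t+\sigma}-f_t$ with small $\sigma>0$. By Corollary \ref{almost},
\begin{align*}
 E(t+\sigma)-E(t)&\ge\E'(f_t)w-C(1+y(t))\|w\|_2^{1+\gamma},\\
 E(t+\sigma)-E(t)&\le\E'(f_{t+\sigma})w+C(1+y(t))\|w\|_2^{1+\gamma}.
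\end{align*}
We divide by $\sigma$. Since $w/\sigma\to\partial_tf$ in $L^2$, both right-hand sides converge to
$-y^2$ in $L^1_{loc}$. So $E$ agrees almost everywhere with a primitive $\bar E$ of $-y^2$. At an
arbitrary $t$ we have $E(t)\le\bar E(t)$ by lower semicontinuity. As $y^2$ is integrable, there are
$s_k\to t$ with $E(s_k)=\bar E(s_k)$ and $|s_k-t|\,y(s_k)^2\to0$. Corollary \ref{almost} gives
$E(t)\ge E(s_k)-C(1+y(s_k))\|f_t-f_{s_k}\|_2\to\bar E(t)$. This proves the energy identity. In
particular \eqref{holder} holds.

Now let $s=t-\tau$, $w=f_t-f_s$ and $I=\int_s^ty^2$. By \eqref{norms} and \eqref{holder},
\[
 \|w\|_{f_s}\le(1+C\tau^\beta)\int_s^ty\le(1+C\tau^\beta)\sqrt{\tau I}.
\]
Corollary \ref{almost} therefore yields
\begin{align*}
 I=E(s)-E(t)&\le y(s)\|w\|_{f_s}+C(1+y(s))\|w\|_2^{1+\gamma}\\
 &\le\big(y(s)+C\tau^\beta(1+y(s))\big)\sqrt{\tau I}.
\end{align*}
For $\mathcal I(\tau)=\int_{t-\tau}^t(1+y^2)$ this means
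\begin{equation}\label{ode}
 \mathcal I(\tau)\le(1+C\tau^\beta)\,\tau\,\big(1+y(t-\tau)^2\big).
\end{equation}
The last factor is $\mathcal I'(\tau)$ for almost every $\tau$. Hence
$(\log\mathcal I)'\ge\tau^{-1}-C\tau^{\beta-1}$, which is the monotonicity.

The second inequality in \eqref{speed} follows from $I\le\Lambda$ and \eqref{ode}. Letting
$\tau\downarrow0$ gives the first one at Lebesgue points of $y^2$. Corollary \ref{lsc} extends it
to all $t$.
\end{proof}

\subsection{Higher regularity}

\begin{lemma}\label{schauder}
Let $f$ be a weak solution in $\U$ on $(t_0,t_1)$ with $y(t)\le K$ and
$\|f_t\|_{C^{2,\alpha}}\le K$. Then
\begin{equation}\label{timeholder}
 \|f_t-f_s\|_{C^k}\le C_K|t-s|^{\frac{2+\alpha-k}4},\qquad k=0,1,2 .
\end{equation}
Suppose also that $f$ is smooth with $W\ge1/K$ on $(t_0,t_1)\times\Omega$, where
$\Omega\subset\Sigma$ is open. Then for $\Omega'\Subset\Omega$ and $\tau>0$ each derivative of $f$
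is bounded on $(t_0+\tau,t_1)\times\Omega'$ in terms of its order and $K,\tau,\Omega,\Omega'$.
\end{lemma}

\begin{proof}
We have $\|f_t-f_s\|_2\le C_K|t-s|$. Interpolation with $C^{2,\alpha}$ in two dimensions gives
\eqref{timeholder}, even with $3+\alpha$ in place of $4$. So $u=f-h$ is bounded in the parabolic
H\"older space $C^{2+\alpha}$, in which one time derivative counts as four space derivatives.

By \eqref{grad}, in local trivializations the equation has the form
\begin{equation}\label{system}
 \partial_tu+a^{ijkl}\partial_{ijkl}u=b_2(\partial^3u,\partial^3u)+b_1\partial^3u+b_0 .
\end{equation}
Where $W>0$, the coefficients are smooth functions of $(x,u,\partial u,\partial^2u,\delta,\lambda)$.
The principal symbol at a covector $z$ is conjugate, by $\Theta_f$, to the map
\[
 \nu\longmapsto W^{p-2}|z|^4\nu+(p-2)W^{p-4}\langle A(z,z),\nu\rangle A(z,z)
\]
of the normal space, which is symmetric and positive definite. So on $(t_0,t_1)\times\Omega$ the
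system is uniformly parabolic in the sense of Petrovskii, with coefficients bounded in $C^\alpha$.

Fix a small backward parabolic cylinder of radius $r_0$ in this set. For $r_0/2\le r\le r_0$ let
$X(r)$ be one plus the $C^{4+\alpha}$ norm of $u$ on the cylinder of radius $r$ with the same
vertex. By interpolation with the $C^{2+\alpha}$ bound, on this cylinder
\[
 \|\partial^3u\|_{C^0}\le CX(r)^{\frac{1-\alpha}2},\qquad\|\partial^3u\|_{C^\alpha}\le CX(r)^{\frac12}.
\]
The interior Schauder estimate for linear parabolic systems \cite{Solonnikov} gives, for $r<r'$
and suitable exponents $k,k'$,
\[
 X(r)\le C(r'-r)^{-k}X(r')^{1-\frac\alpha2}\le\tfrac12X(r')+C(r'-r)^{-k'} .
\]
The usual iteration bounds $X(r_0/2)$. Differentiating \eqref{system} and applying the linear
estimate again bounds all further derivatives.
\end{proof}

\section{Regularity of solutions}\label{sec:solutions}

\subsection{Smooth initial data}

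\begin{proposition}\label{smooth}
If $\delta>0$ and $f_0$ is a smooth immersion, then $\partial_tf=-\nabla\E(f)$ has a smooth
solution on $[0,\infty)\times\Sigma$ with initial value $f_0$.
\end{proposition}

\begin{proof}
In a chart the flow is the quasilinear parabolic system \eqref{system}, which has a smooth
solution for a short time. Composing with the flow of a vector field removes the tangential
velocity. Suppose that a smooth solution cannot be continued beyond $T<\infty$. By Lemma
\ref{charts} we can represent it in one chart on some interval $[T-3\tau,T)$. Proposition
\ref{elliptic} and Theorem \ref{monotone} bound $y(t)$ and $\|f_t\|_{C^{2,\alpha}}$ on
$[T-2\tau,T)$. Since $W\ge\delta$, Lemma \ref{schauder} bounds all derivatives on $(T-\tau,T)$. So
the solution extends smoothly to $T$ and then beyond, a contradiction.
\end{proof}

\subsection{Arbitrary weak solutions}
Now let $\delta\ge0$, and let $f_*\in\U$ satisfy $\E(f_*)\le\Lambda$. Choose positive numbers
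$\delta_j\ge\delta$ with $\delta_j\to\delta$, and smooth $f^j_0\in\U$ that converge to $f_*$ in
$W^{2,p}$. Proposition \ref{smooth} and Lemma \ref{charts}, with $\Lambda+1$ in place of
$\Lambda$, give smooth flows $f^j$ of $\E_{\delta_j}$ in $\U$ on a common time interval. We call
them \emph{approximating flows} of $f_*$, and we write $y_j(t)$ for the norms of their gradients.

\begin{proposition}\label{transfer}
The conclusions of Proposition \ref{elliptic} hold for all $\delta\ge0$ and all $f\in\U$ with
$\E(f)\le\Lambda$ and $y(f)<\infty$.
\end{proposition}

\begin{proof}
Let $f^j$ be approximating flows of $f$ on $[0,T]$. Put $w=f^j_t-f$ and $I_j(t)=\int_0^ty_j^2$. For
small $T$ and large $j$ we have $\|w\|_{C^1}\le\eps_0$. With $o(1)\to0$ as $j\to\infty$, uniformly
in $t$,
\[
 \|w\|_2\le C\sqrt{tI_j(t)}+o(1).
\]
We apply Corollary \ref{almost} to $\E_\delta$, using the estimate for the smooth immersion
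$f^j_t$. This is allowed because $\delta\le\delta_j$. Since also $\E_\delta\le\E_{\delta_j}$, we get
\[
 I_j(t)\le\E_\delta(f)-\E_\delta(f^j_t)+o(1)
 \le C\big(y(f)+(1+y_j(t))\|w\|_2^\gamma\big)\|w\|_2+o(1).
\]

We claim that there is a constant $L\ge1$ such that, for every small $T$ and all large $j$, some
$t_j\in[0,T]$ satisfies $y_j(t_j)\le L(1+y(f))$. Otherwise $y_j>L(1+y(f))$ on $[0,T]$ along a
subsequence, and so $I_j(t)\ge t$. Fix $t_*\in(0,T)$. On $[t_*,T]$ the terms $o(1)$ can be absorbed
for large $j$, which gives
\[
 I_j\le C\big(L^{-1}+T^{\gamma/2}\big)\,y_j\sqrt{tI_j}\le\tfrac12\,y_j\sqrt{tI_j}
\]
if $L$ is large and $T$ is small. Thus $4I_j\le tI_j'$ on $[t_*,T]$, and
\[
 t_*\le I_j(t_*)\le(t_*/T)^4(\Lambda+1).
\]
This is false for small $t_*$, which proves the claim.

Letting $T\to0$, we obtain a sequence of smooth immersions $f^j_{t_j}\to f$ in $L^2$ with
$y_j(t_j)\le L(1+y(f))$. By Proposition \ref{elliptic}(b) they converge in $C^2$. Hence
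$\nabla\E_{\delta_j}(f^j_{t_j})\rightharpoonup\nabla\E_\delta(f)$ in $L^2$, and (a), (b) and (c)
pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, existence and part \textup{(i)}]
Existence is contained in Theorem \ref{weak}. Let $f$ be any weak solution. On a bounded time
interval, Lemma \ref{charts} applies with some $\Lambda$. By Proposition \ref{transfer}, so does
Theorem \ref{monotone}. This gives the energy identity, and hence $\Lambda$ can be chosen in terms
of $\E(f_0)$, $\delta$ and $\lambda$ alone. Now use \eqref{speed} with $\tau=\min\{t,\tau_0\}$ in
the finitely many charts of Lemma \ref{charts}(a). We obtain
\begin{equation}\label{global}
 y(t)^2\le C\big(1+\min\{t^{-1},y(0)^2\}\big).
\end{equation}
The $C^{2,\alpha}$ bound and the curvature bound follow from Proposition \ref{transfer}.
\end{proof}

\section{Uniqueness and smoothness}\label{sec:unique}

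\begin{proposition}\label{unique}
Let $f$ and $\tf$ be weak solutions in $\U$ on $[0,T]$ with $f_0=\tf_0$. If $\delta>0$ or
$y(f_0)<\infty$, then $f=\tf$.
\end{proposition}

\begin{proof}
By \eqref{global} and continuity it is enough to prove this for a short time. So we may assume
that $w=\tf-f$ is as small in $C^1$ as we like. Let $\Phi(t)=\frac12\|w\|_{f_t}^2$,
$v=\partial_tf$ and $\tilde v=\partial_t\tf$. Away from $t=0$ both solutions are continuous in
$C^2$ and Lipschitz in $L^2$. We test both equations with $w$, and we integrate by parts in the
term that contains $\partial_tM_f=\partial_\xi M(Df)Dv$. This gives
\begin{align*}
 \Phi'+R(f,\tf)+R(\tf,f)={}&\int\langle(M_f-M_{\tf})\tilde v,w\rangle dx\\
 &-\frac12\int\big\langle v,\operatorname{div}\big(\partial_\xi M(Df)(w,w)\big)\big\rangle dx .
\end{align*}
No derivative of $v$ remains, so the formula for $\Phi'$ is justified by mollification in time.
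Inserting $v=-\Theta_f\nabla\E(f)$ and the same expression for $\tilde v$, we get
\begin{equation}\label{diff}
\begin{aligned}
 \Phi'+R(f,\tf)+R(\tf,f)\le{}&\int b(\nabla\E(f),w,Dw)+\tilde b(\nabla\E(\tf),w,Dw)\,dx\\
 &+C\int Z|v||w|^2dx .
\end{aligned}
\end{equation}
Here $Z=1+W_f$, and the trilinear forms $b$ and $\tilde b$ are smooth functions of $(x,Df,D\tf)$.

\emph{The case $\delta>0$.} We allow the constants to depend on $\delta$. By Lemma \ref{convex},
each remainder is at least $c\|w\|_{H^2}^2-C\int Z^p|w|_1^2$. Proposition \ref{transfer} and
interpolation give
\[
 \int Z^p|w|_1^2dx\le C\|Z^p\|_2\|w\|_{W^{1,4}}^2\le C(1+y)^{\frac12}\|w\|_{H^2}^{\frac32}\|w\|_2^{\frac12}.
\]
With $\tilde y(t)=y(\tf_t)$, the right-hand side of \eqref{diff} is at most
\[
 C(y+\tilde y)\big(\|w\|_4\|Dw\|_4+\|w\|_\infty^2\big)\le C(y+\tilde y)\|w\|_{H^2}\|w\|_2 .
\]
By Young's inequality $\Phi'\le C(1+y^2+\tilde y^2)\Phi$. The coefficient is integrable and
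$\Phi(0)=0$, so $\Phi=0$.

\emph{The case $\delta=0$.} Now $\lambda>0$, and $y$ and $\tilde y$ are bounded by \eqref{global}.
So both solutions are bounded in $C^{2,\alpha}$, and $b$ and $\tilde b$ are bounded in
$W^{1,\infty}$. Put $\D=\D_f(w)+\D_{\tf}(w)$. We use Lemma \ref{convex} once with $W_f$ and once
with $W_{\tf}$. As $\|w\|_{C^1}$ is small, it gives
\[
 R(f,\tf)+R(\tf,f)\ge c\,\D-C\int\big(W_f^{p-2}+W_{\tf}^{p-2}\big)|Dw|^2dx-C\|w\|_2^2 .
\]
By Proposition \ref{transfer}, estimate (c) of Proposition \ref{elliptic} applies to $f_t$ and to
$\tf_t$. It bounds the integral here and the trilinear terms in \eqref{diff} by
$\eps\D+C_\eps\|w\|_2^2$. The last term in \eqref{diff} is at most
$C\|w\|_4^2\le\eps\D+C_\eps\|w\|_2^2$. Hence $\Phi'\le C\Phi$, and again $\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts \textup{(ii)} and \textup{(iii)}]
Part (iii) follows from Lemma \ref{charts} and Proposition \ref{unique}, applied on successive
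intervals of length $\tau_0$.

For (ii), fix $t_0>0$ and represent the solution on $[t_0,t_0+\tau_0]$ in a chart whose core
contains $f_{t_0}$. Let $f^j$ be approximating flows of $f_{t_0}$, started at time $t_0$. By
\eqref{holder}, a subsequence converges in $C^0C^1$ and weakly in $H^1L^2$. By \eqref{speed},
Proposition \ref{elliptic}(b) and \eqref{timeholder}, it converges in $C^2$, locally uniformly for
$t>t_0$. The limit is therefore a weak solution for $\E_\delta$. Since $y(t_0)<\infty$, it equals
$f$ by Proposition \ref{unique}. Near any point with $t>t_0$ and $W>0$, Lemma \ref{schauder}
bounds all derivatives of $f^j$ independently of $j$. So $f$ is smooth there.
\end{proof}

\section{Asymptotic behavior}\label{sec:asymp}

It remains to prove part (iv) of Theorem \ref{main}. Since $y^2$ is integrable on $(0,\infty)$,
\eqref{speed} gives
\[
 \limsup_{t\to\infty}\big(1+y(t)^2\big)\le e^{C\tau^\beta}\qquad\text{for every }\tau\in(0,\tau_0].
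\]
So $y(t)\to0$. Let $t_k\to\infty$. By Lemma \ref{charts}(a) and part (i), a subsequence of the
$f_{t_k}$ converges in $C^2$ in one chart, after translation and reparametrization. The limit
$f_\infty$ is critical by Corollary \ref{lsc}, and $\E(f_t)\downarrow\E(f_\infty)$.

Assume now that $W_{f_\infty}>0$ everywhere. We shall use the following observation twice. If
$t\ge2$ and $f_t$ lies in the core of a chart with $W\ge\kappa>0$, then by \eqref{timeholder} we
have $W\ge\kappa/2$ on a time interval of fixed length around $t$. By part (ii) and Lemma
\ref{schauder}, all derivatives of $f_t$ are then bounded independently of $t$. In particular
$f_\infty$ is smooth.

We pass to the chart with $h=f_\infty$ and $N$ the normal bundle of $h$, and follow Simon
\cite{Simon}. The $L^2(dx)$-gradient of $u\mapsto\E(h+u)$ is
\[
 \mathcal M(u)=J_{h+u}\,(\Id-\Pi)\nabla\E(h+u).
\]
As in \eqref{system}, it is linear in the fourth and at most quadratic in the third derivatives of
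$u$. Its coefficients are analytic in $(u,Du,D^2u)$ near zero, uniformly in $x$, because $W_h>0$.
In two dimensions $H^4\subset C^2\cap W^{3,4}$. Hence $\mathcal M:H^4(N)\to L^2(N)$ is analytic near
$0$. Its derivative at $0$ is a formally self-adjoint elliptic operator of order four with smooth
coefficients, so it is Fredholm of index zero. For an analytic gradient map with this property,
\cite[Theorem 2]{FM} provides $\vartheta\in[\frac12,1)$ such that
\begin{equation}\label{LS}
 |\E(h+u)-\E(h)|^\vartheta\le C\|\mathcal M(u)\|_2\le Cy(h+u)
\end{equation}
for all $u$ that are small in $H^4$.

Suppose that $t\ge2$ and that a translate of $f_t$ is represented by $h+u_t\in\U$ with
$\|u_t\|_2\le\sigma$. If $\sigma$ is small, the $C^{2,\alpha}$ bound shows that $u_t$ is small in
$C^2$. So $h+u_t$ is in the core and $W\ge\frac12\min W_h$. By the observation above, $u_t$ is
bounded in every $C^k$, and hence small in $H^4$. We fix $\sigma$ so that \eqref{LS} applies to
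all such $u_t$.

If $\E(f_t)=\E(h)$ at a finite time, the solution is stationary from then on and we are done.
Otherwise, as long as $\|u_t\|_2\le\sigma$, the energy identity and \eqref{LS} give
\[
 \|\partial_tu\|_2\le Cy(t)\le-C\frac d{dt}\big(\E(f_t)-\E(h)\big)^{1-\vartheta}.
\]
Choose $k$ so large that, after one fixed translation of the solution,
\[
 \|u_{t_k}\|_2+C\big(\E(f_{t_k})-\E(h)\big)^{1-\vartheta}<\sigma .
\]
Then the solution stays in the chart with $\|u_t\|_2<\sigma$ for all $t\ge t_k$, and
$\int_{t_k}^\infty\|\partial_tu\|_2\,dt<\infty$. So $u_t$ converges in $L^2$, and by interpolation
in every $C^k$. The limit is critical because $y(t)\to0$. Theorem \ref{main} is proved.\qed

\end{document}
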